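# Finiteness of the Hofer–Zehnder capacity for cotangent bundles of non-aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be a closed manifold that is not a $K(\pi,1)$. We prove that bounded subsets of $T^*Q$ have finite $\pi_1$-sensitive Hofer–Zehnder capacity, for the standard symplectic form and for every magnetic twist of it. This proves the almost existence conjecture of Barraud, Damian, Humilière and Oancea, and the Weinstein conjecture for all closed hypersurfaces of contact type in these cotangent bundles. The main step is to construct a differential graded local system on the free loop space from the Hopf algebra of the double loop space of $Q$.

## 1. Introduction

Let $U$ be an open subset of a symplectic manifold $M$. Call $H\in C_c^\infty(U)$ *slow* if

- $H\ge0$, and $H=\max H$ on a nonempty open set;
- $H$ has no nonconstant periodic orbit of period at most $1$ that is contractible in $M$.

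The *$\pi_1$-sensitive Hofer–Zehnder capacity* is
$$c^\circ_{HZ}(U)=\sup\{\max H : H \text{ slow}\}.$$
It bounds the ordinary Hofer–Zehnder capacity from above.

Throughout, $Q$ is a closed connected smooth $n$-manifold. It is *aspherical* if $\pi_j(Q)=0$ for all $j\ge2$. Given a closed 2-form $\sigma$ on $Q$, put $\omega_\sigma=d\lambda+\tau^*\sigma$, where $\lambda$ is the Liouville form and $\tau:T^*Q\to Q$ is the projection.

**Conjecture** (Barraud–Damian–Humilière–Oancea [BDHO2, Conjecture 1.2]). *If $Q$ is not aspherical, then near any compact regular level of a Hamiltonian on $(T^*Q,d\lambda)$, almost every level carries a contractible periodic orbit.*

The conjecture is restated in the 2026 problem list [OP], together with the stronger conjecture that $c^\circ_{HZ}(D^*Q)<\infty$ for the unit disc bundle.

### Previous results

For the standard symplectic form, the following was known.

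- Hofer and Viterbo [HV] treated hypersurfaces enclosing the zero section, without contractibility. Viterbo [V] proved the Weinstein conjecture in $T^*Q$ for simply connected $Q$.
- Irie [I] bounded the ordinary capacity when, for example, $Q$ has a circle action with noncontractible orbits.
- Albers, Frauenfelder and Oancea [AFO] proved $c^\circ_{HZ}(D^*Q)<\infty$ when the Hurewicz map $\pi_2(Q)\to H_2(Q)$ is nonzero.
- Frauenfelder and Pajitnov [FP] proved the same when $Q$ is rationally inessential, meaning that $[Q]$ vanishes in $H_n(B\pi_1Q;\mathbb Q)$.
- In [BDHO2], almost existence is proved for restricted classes of hypersurfaces, such as those enclosing a closed manifold of degree $\pm1$ over an orientable non-aspherical $Q$. Finiteness is proved there for manifolds "abundant with 2-spheres". The examples given are all rationally inessential.

For magnetic forms, Asselle and Benedetti [AB] proved almost existence for Tonelli Hamiltonians over non-aspherical $Q$, above the largest critical value. Groman and Merry [GM] proved finiteness of the capacity when $Q$ is orientable and $\sigma$ does not vanish on $\pi_2(Q)$.

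### New results

**Theorem A.** *Let $Q$ be a closed connected manifold that is not aspherical, and let $\sigma$ be any closed 2-form on $Q$. Then $c^\circ_{HZ}(U)<\infty$ for every bounded open set $U\subset(T^*Q,\omega_\sigma)$.*

**Corollary B.** *For such $Q$ and $\sigma$, the following hold in $(T^*Q,\omega_\sigma)$.*

1. *Near any compact regular level of a smooth Hamiltonian, almost every level carries a nonconstant contractible periodic orbit.*
2. *Every closed hypersurface of contact type carries a closed characteristic that is contractible in $T^*Q$.*

The case $\sigma=0$ proves both conjectures above. New examples include $T^n\#T^n$ for $n\ge4$ and $T^{3l}\#(S^l\times S^{2l})$ for $l\ge3$. These are rationally essential and have $\pi_2=0$. The second family is singled out in [BDHO2, §1.2.1] as one for which no known technique gives finiteness.

The hypothesis on $Q$ cannot be dropped, since nonpositively curved manifolds have no contractible closed geodesics. We do not address the ordinary capacity for aspherical $Q$.

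Let $L$ be the space of contractible free loops in $Q$. Let $i:Q\to L$ be the inclusion of the constant loops and $j:\{\star\}\to Q$ the inclusion of the base point. A criterion from [BDHO2], recalled in §2, reduces the case $\sigma=0$ to a topological problem, which we solve.

**Theorem C.** *Let $Q$ be oriented and not aspherical. There is a DG local system $\mathcal F$ on $L$ such that*

1. *$H_m(L;\mathcal F)=0$ for all $m\ge n$;*
2. *some $\alpha\in H_n(Q;i^*\mathcal F)$ satisfies $j_!\alpha\ne0$.*

### Method

We follow the principle behind Riegel's model for the Chas–Sullivan product [R]. Loop space homology is Morse homology of the base with coefficients in the fibre. One intersects on the base, multiplies on the fibre, and the two kinds of operation commute.

Here the intersection is $j_!$. Concatenation in the fibre $\Omega Q$ makes $\Lambda=H_*(\Omega_0^2Q)$ a commutative Hopf algebra. If $\Lambda$ has a non-nilpotent element of positive degree, we invert it, which kills the homology of the fibre. Otherwise the dual of $\Lambda$ is flat, and using it as coefficients moves the homology of the fibre into negative degrees.

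Both constructions must be compatible with the holonomy of $\Omega Q$. They must also allow $\Lambda$ to be of infinite type, as happens for many infinite fundamental groups.

## 2. Results used

We write $\Omega X$ for the Moore loop space and $C_*$ for normalized cubical chains. A *DG local system* on $X$ is a right DG module $\mathcal F$ over $C_*(\Omega X;\mathbb Z)$.

For a Morse function $f$ on $Q$, the Barraud–Cornea twisting cocycle $(m_{x,y})$ defines a complex
$$C_*(Q;\mathcal F)=\mathcal F\otimes\langle\operatorname{Crit}f\rangle,\qquad \partial(v\otimes x)=\partial v\otimes x+(-1)^{|v|}\sum_y v\,m_{x,y}\otimes y.$$
The filtration by Morse index is finite, so a quasi-isomorphism of coefficients induces an isomorphism on $H_*(Q;-)$. We use three facts about this theory.

**(M1)** [BDHO1, Theorem B and Chapter 13]. The complex $C_*(Q;C_*(\Omega Q;\mathbb Z))$ is a semi-free resolution of the trivial left module $\mathbb Z$. For $X=Q$ or $L$,
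$$H_*(X;\mathcal F)\cong\operatorname{Tor}^{C_*(\Omega X;\mathbb Z)}_*(\mathcal F,\mathbb Z).$$
For $L$, the left side is a direct limit over finite-dimensional approximations, and Tor commutes with this limit.

**(M2)** [BDHO1, Chapter 9], [R, §5.3]. For oriented $Q$, the shriek map $j_!:H_m(Q;\mathcal F)\to H_{m-n}(\mathcal F)$ commutes with morphisms of coefficients. For constant coefficients, $j_![Q]=\pm1$.

**(M3)** [BDHO2, Proposition 6.7]. Suppose that $Q$ is oriented, that $\mathcal F$ is a DG local system on $L$, and that $\alpha\in H_*(Q;i^*\mathcal F)$ satisfies
$$j_!\alpha\ne0,\qquad i_*\alpha=0\in H_*(L;\mathcal F).$$
Then $c^\circ_{HZ}(D^*Q)<\infty$.

In §§3–5, chains and homology have coefficients in a prime field $k$, chosen in Lemma 1. For a DG $k$-algebra $D$, the symbol $M\otimes^{\mathbb L}_DM'$ denotes the two-sided bar construction. It is associative, it preserves quasi-isomorphisms, and $M\otimes_D^{\mathbb L}D\to M$ is a quasi-isomorphism.

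The filtration by bar length is bounded below and exhaustive. It therefore gives a convergent spectral sequence, also for unbounded modules:
$$\operatorname{Tor}^{H(D)}(H(M),H(M'))\ \Longrightarrow\ H(M\otimes_D^{\mathbb L}M').\tag{1}$$

A DG module $\mathcal F$ over $C_*(\Omega X;k)$ is in particular a DG local system. Since integral chains are free abelian, (M1) identifies $H_*(X;\mathcal F)$ with the homology of $\mathcal F\otimes^{\mathbb L}_{C_*(\Omega X;k)}k$.

## 3. The algebra of the double loop space

Assume from now on that $Q$ is not aspherical. Evaluation is a fibration $\operatorname{ev}:L\to Q$ with section $i$. Its fibre $Y$ is the space of contractible based loops. Consider three submonoids of $\Omega L$:

- $G=\Omega Q$, included by means of $i$;
- $N$, the identity component of $\Omega Y$, so that $N\simeq\Omega_0^2Q$;
- $\Gamma$, the union of the components of $\Omega L$ that meet $G$.

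These spaces have the homotopy type of CW complexes. The homotopy sequence of $\operatorname{ev}$ splits, so both multiplication maps
$$G\times N\to\Gamma,\qquad N\times G\to\Gamma\tag{2}$$
are homotopy equivalences. Put
$$A=C_*(G),\qquad R=C_*(N),\qquad B=C_*(\Gamma),\qquad \Lambda=H_*(N).$$
Since $Y$ is an H-space, $\Lambda$ is a connected graded-commutative Hopf algebra.

**Lemma 1.** *There is a prime field $k$ for which $\Lambda\ne k$.*

*Proof.* We first show that $\pi_m(Q)\ne0$ for some $m\ge3$. Otherwise the universal cover $\widetilde Q$ is a $K(\Pi,2)$ with $\Pi\ne0$. We exhibit a non-nilpotent cohomology class of positive degree, which is impossible on a finite-dimensional manifold.

If $\Pi$ has an element of infinite order, the inclusion $\mathbb Z\to\mathbb Q$ factors through $\Pi$. This gives a class in $H^2(\widetilde Q;\mathbb Q)$ that pulls back to a generator of $H^2(\mathbb{CP}^\infty;\mathbb Q)$.

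If $\Pi$ has an element of prime order $p$, the inclusion $\mathbb Z/p\to\mathbb Q/\mathbb Z$ factors through $\Pi$. Apply the integral Bockstein to the resulting class in $H^2(\widetilde Q;\mathbb Q/\mathbb Z)$ and reduce mod $p$. We obtain $w\in H^3(\widetilde Q;\mathbb F_p)$ that pulls back to $\beta\iota$ on $K(\mathbb Z/p,2)$. By the Serre–Cartan computation, $\beta\iota$ is a polynomial generator for $p=2$, and $\beta P^1\beta\iota$ is one for odd $p$. Hence $w$ or $\beta P^1w$ is not nilpotent.

Thus the connected H-space $N$ has a nonzero homotopy group. By the Hurewicz theorem, its reduced integral homology is nonzero. So its reduced homology is nonzero over $\mathbb Q$ or over some $\mathbb F_p$. ∎

Fix such a field. Let $S$ be the set of homogeneous non-nilpotent elements of $\Lambda$. Let $\Lambda^\vee$ be the graded dual of $\Lambda$, placed in nonpositive degrees, with right action $(\phi x)(y)=\phi(xy)$.

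**Lemma 2.**

1. *$S$ is closed under multiplication, and its elements are central non-zero-divisors of $\Lambda$.*
2. *Suppose $S$ has no element of positive degree. Then $\operatorname{Tor}_p^\Lambda(\Lambda^\vee,k)=0$ for $p>0$, and $\Lambda^\vee\otimes_\Lambda k$ is concentrated in strictly negative degrees.*

*Proof.* By induction on degree, each homogeneous element of $\Lambda$ lies in a finite-dimensional graded subcoalgebra. Hence $\Lambda$ is the directed union of its finitely generated Hopf subalgebras $\Lambda'$. The Hopf–Borel theorem [MM, Theorem 7.11] gives an algebra isomorphism
$$\Lambda'\cong k[y_1,\dots,y_r]\otimes\bigotimes_{l=1}^e k[z_l]/(z_l^{h_l}),\tag{3}$$
with generators of positive degree. The ideal $J=(z_1,\dots,z_e)$ is nilpotent, and each $J^m/J^{m+1}$ is free over the domain $\Lambda'/J=k[y_1,\dots,y_r]$.

An element of $\Lambda'$ is therefore non-nilpotent exactly when it is nonzero modulo $J$. Such elements are closed under multiplication. They act injectively on each $J^m/J^{m+1}$, hence on $\Lambda'$. Passing to the union gives the same statements for $\Lambda$. Unless $k$ has characteristic two, elements of $S$ have even degree, so in all cases they are central. This proves the first assertion.

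Under the hypothesis of the second assertion, $r=0$ in (3). Thus $\Lambda'$ is finite-dimensional, and $(\Lambda')^\vee$ is free of rank one over $\Lambda'$, generated by the functional dual to the top monomial.

A connected Hopf algebra is free over each Hopf subalgebra [MM, Theorem 4.4], so we may write $\Lambda\cong\Lambda'\otimes V$. Because $\Lambda'$ is finite-dimensional,
$$\Lambda^\vee\cong V^\vee\otimes(\Lambda')^\vee$$
is a free $\Lambda'$-module. The bar complex over $\Lambda$ is the directed union of the bar complexes over the $\Lambda'$. Hence, for $p>0$,
$$\operatorname{Tor}^\Lambda_p(\Lambda^\vee,k)=\varinjlim_{\Lambda'}\operatorname{Tor}^{\Lambda'}_p(\Lambda^\vee,k)=0.$$

Finally, the degree zero part of $\Lambda^\vee$ is spanned by the augmentation $\varepsilon$. By Lemma 1 there is a nonzero $x\in\Lambda$ of positive degree. Choose $\phi$ of degree $-|x|$ with $\phi(x)=1$. Then $\varepsilon=\phi x$, so $\varepsilon$ vanishes in $\Lambda^\vee\otimes_\Lambda k$. ∎

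Call a right $\Lambda$-module *$S$-torsion* if each of its elements is killed by some element of $S$. By Lemma 2(1), this property passes to submodules, quotients, extensions, direct sums and direct limits.

Let $\mathcal H=H_*(\Gamma)$. By (2), multiplication $\Lambda\otimes H_*(G)\to\mathcal H$ is bijective. The next lemma is an Ore condition. It lets us invert an element of $S$ even when the holonomy does not fix it.

**Lemma 3.** *For $s\in S$, left multiplication by $s$ is injective on $\mathcal H$, and the right $\Lambda$-module $\mathcal H/s\mathcal H$ is $S$-torsion.*

*Proof.* Injectivity follows from Lemma 2(1), because $\mathcal H$ is free as a left $\Lambda$-module.

By (2), there is a map $(c,e):G\times N\to N\times G$ such that the maps $(g,\nu)\mapsto g\nu$ and $(g,\nu)\mapsto c(g,\nu)e(g,\nu)$ are homotopic. The map $\Omega\operatorname{ev}$ is the identity on $G$ and sends $N$ to constant Moore loops. Applying it shows that $e$ is homotopic to the projection onto $G$. Thus $g\nu\simeq c(g,\nu)g$.

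For $x\in\Lambda$ and $a\in H_*(G)$ with coproduct $\sum a'\otimes a''$, this gives
$$ax=\sum\pm\,c_*(a'\times x)\,a''.\tag{4}$$
Taking $a=g\in\pi_1Q\subset H_0(G)$, we find that $gxg^{-1}=c_*(g\times x)$ lies in $\Lambda$. Conjugation by $g$ is therefore a graded automorphism of $\Lambda$, and it preserves $S$.

Put $\Phi_m=\Lambda\cdot H_{\le m}(G)$ and $\Phi_{-1}=0$. By (4), each $\Phi_m$ is a right $\Lambda$-submodule. If $a\in H_m(G)$ is supported in the component $g$, then (4) also gives
$$ax\equiv\pm(gxg^{-1})\,a\pmod{\Phi_{m-1}}.\tag{5}$$

We prove by induction on $m$ that for every $b\in\Phi_m$ there is $t\in S$ with $bt\in s\mathcal H$. The case $m=-1$ is trivial. Modulo $\Phi_{m-1}$, write $b$ as a finite sum $\sum x_la_l$, where $x_l\in\Lambda$ and $a_l\in H_m(G)$ is supported in a component $g_l$. Set
$$t=\prod_l g_l^{-1}sg_l\in S.$$
Each $g_ltg_l^{-1}$ lies in $s\Lambda$, and $s$ is central in $\Lambda$. By (5), $bt=sb_1+b_2$ with $b_1\in\mathcal H$ and $b_2\in\Phi_{m-1}$. By induction, $b_2t'\in s\mathcal H$ for some $t'\in S$. Then $btt'\in s\mathcal H$. ∎

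## 4. Construction of the coefficients

Call a right DG $A$-module $F$ *pointed* if there are morphisms of right DG $A$-modules
$$k\xleftarrow{\ \simeq\ }E\xrightarrow{\ u\ }F,$$
where the first is a quasi-isomorphism and $u$ is nonzero on homology. This is a strict way of specifying an $A_\infty$-morphism $k\to F$, of the kind used in [R], that is nonzero on homology.

**Proposition 4.** *There is a right DG $B$-module $F$ that is pointed as an $A$-module and satisfies*
$$H_m(F\otimes^{\mathbb L}_Rk)=0\qquad\text{for all }m\ge0.\tag{6}$$

*Proof.* **Case 1: $S$ has no element of positive degree.**

Let $W=B\otimes_A^{\mathbb L}k$, a left $B$-module, and let $F$ be its graded dual. By (2), multiplication $R\otimes A\to B$ is a quasi-isomorphism of $(R,A)$-bimodules. Hence $H(W)\cong\Lambda$ as a left $\Lambda$-module, and $H(F)\cong\Lambda^\vee$ as a right $\Lambda$-module.

The augmentation $W\to k$ is a $B$-linear chain map that is nonzero on homology. Its dual $k\to F$ shows that $F$ is pointed. By Lemma 2(2), the spectral sequence (1) for $F\otimes_R^{\mathbb L}k$ is concentrated in negative total degrees. This proves (6).

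**Case 2: some $s\in S$ has degree $d>0$.**

Start with the right $B$-module $F^0=k\otimes_A^{\mathbb L}B$. By (2), multiplication $A\otimes R\to B$ is a quasi-isomorphism of $(A,R)$-bimodules. Hence $H(F^0)\cong\Lambda$ as a right $\Lambda$-module. The inclusion $k\otimes_A^{\mathbb L}A\to F^0$ hits the class $1$, so $F^0$ is pointed.

We invert $s$ by the cell-attaching construction of finite localizations (compare [Mi]). Represent $s$ by a cycle in $R$. Left multiplication by this cycle is a morphism of right DG $B$-modules $B[d]\to B$, where $[d]$ raises degrees by $d$. Let $K$ be its cone. By Lemma 3,
$$H(K)\cong\mathcal H/s\mathcal H$$
is $S$-torsion.

Given $F^r$, define $F^{r+1}\supset F^r$ to be the cone of the tautological map
$$\bigoplus_{(l,\varphi)}K[l]\longrightarrow F^r.$$
The sum runs over all $l\in\mathbb Z$ and all morphisms of DG $B$-modules $\varphi:K[l]\to F^r$. Put $F=\bigcup_rF^r$.

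*The module $F$ is pointed.* Each $F^{r+1}/F^r$ is a direct sum of shifts of $K$. By long exact sequences and passage to the direct limit, $H(F/F^0)$ is $S$-torsion. By Lemma 2(1), no nonzero element of $H(F^0)=\Lambda$ is killed by an element of $S$. The connecting map $H(F/F^0)\to H(F^0)$ therefore vanishes. So $H(F^0)\to H(F)$ is injective, and $F$ is pointed.

*The module $F$ satisfies (6).* The module $K$ has two generators. Every morphism $K[l]\to F$ thus lands in some $F^r$ and becomes null-homotopic in $F^{r+1}$. Hence $\operatorname{Hom}_B(K,F)$ is acyclic.

Apply $\operatorname{Hom}_B(-,F)$ to the sequence $0\to B\to K\to B[d+1]\to0$, which splits as a sequence of graded modules. The resulting connecting map is, up to sign, right multiplication by $s$ on $H(F)$. This multiplication is therefore bijective.

Since $s$ is central in $\Lambda$, its actions on $H(F)$ and on $k$ induce the same endomorphism of $\operatorname{Tor}^\Lambda(H(F),k)$. The first action is invertible, and the second is zero because $d>0$. So this Tor vanishes. By (1), $F\otimes_R^{\mathbb L}k$ is acyclic. ∎

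## 5. Proof of Theorem C

We first pass from the fibre to the total space, using the Morse complex of the base. Regard left $A$-modules as left $B$-modules through the homomorphism $\operatorname{ev}_*:B\to A$.

**Lemma 5.** *If a right DG $B$-module $F$ satisfies (6), then $H_m(F\otimes_B^{\mathbb L}k)=0$ for all $m\ge n$.*

*Proof.* Let $I\subset A$ be the algebra of chains on the constant Moore loops. These loops form the contractible monoid $[0,\infty)$, so $I\to k$ is a quasi-isomorphism. Also $\operatorname{ev}_*(R)\subset I$. There is thus a morphism of left $B$-modules
$$B\otimes_R^{\mathbb L}I\to B\otimes_RI\to A,\qquad b\otimes v\mapsto\operatorname{ev}_*(b)\,v.$$
Using the quasi-isomorphism $A\otimes R\to B$, we identify it on homology with multiplication $A\otimes I\to A$. It is therefore a quasi-isomorphism.

Consequently the right $A$-module $\mathcal G=F\otimes_B^{\mathbb L}A$ satisfies, as a complex,
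$$\mathcal G\simeq F\otimes_R^{\mathbb L}I\simeq F\otimes_R^{\mathbb L}k.$$
By (6), its homology lies in negative degrees.

Now resolve $k$ by the Morse complex $C_*(Q;A)$, as in (M1). This gives
$$F\otimes_B^{\mathbb L}k\ \simeq\ F\otimes_B^{\mathbb L}C_*(Q;A)\ =\ C_*(Q;\mathcal G).$$
The filtration by Morse index has quotients $\mathcal G\otimes\langle\operatorname{Crit}_pf\rangle$ for $0\le p\le n$. Each of these has homology only in degrees less than $n$. ∎

*Proof of Theorem C.* Take $F$ from Proposition 4. Put $\widehat B=C_*(\Omega L)$ and
$$\mathcal F=F\otimes_B^{\mathbb L}\widehat B.$$
This is a DG local system on $L$. By (M1) and Lemma 5, for $m\ge n$,
$$H_m(L;\mathcal F)\cong H_m(\mathcal F\otimes^{\mathbb L}_{\widehat B}k)\cong H_m(F\otimes_B^{\mathbb L}k)=0.$$

The components of $\Gamma$ form a subgroup of $\pi_0(\Omega L)$. Hence $B$ is a direct summand of $\widehat B$ as a $B$-bimodule, the complement being the chains on the other components. So $F\otimes_B^{\mathbb L}B$ is a direct summand of $\mathcal F$ over $B$.

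Let $k\leftarrow E\to F$ exhibit $F$ as pointed, and put $E'=E\otimes_A^{\mathbb L}A$. Then $E'\to k$ is a quasi-isomorphism, and the $A$-linear composite
$$u':E'\to F\otimes_B^{\mathbb L}B\to i^*\mathcal F$$
is injective on $H_0(E')\cong k$.

Let $\xi\in H_n(Q;E')$ correspond to $[Q]\in H_n(Q;k)$, and set $\alpha=u'_*\xi$. By (M2), $j_!\xi=\pm1$ and
$$j_!\alpha=u'_*(j_!\xi)\ne0.\qquad\blacksquare$$

*Remark.* The module $\mathcal F$ need not be bounded below, but (M3) can also be applied with one that is. Indeed, $\mathcal F$ is the union of its canonical truncations $\mathcal F_{\ge-r}$, which are DG submodules, and Tor commutes with this union. For large $r$, the class $\alpha$ therefore lifts to a class with coefficients in $\mathcal F_{\ge-r}$ that is killed by $i_*$ and not by $j_!$.

## 6. Proofs of Theorem A and Corollary B

A slow Hamiltonian pulls back, under a finite covering of $Q$, to a slow Hamiltonian with the same maximum. Coverings preserve higher homotopy groups. We may therefore assume that $Q$ is oriented.

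### The standard form

Take $\mathcal F$ and $\alpha$ from Theorem C. Then $j_!\alpha\ne0$, while $i_*\alpha$ lies in $H_n(L;\mathcal F)=0$. By (M3), $c^\circ_{HZ}(D^*Q)<\infty$. Fibrewise scaling and monotonicity give Theorem A for $\sigma=0$.

### Magnetic forms

If $\sigma$ does not vanish on $\pi_2(Q)$, the assertion for oriented $Q$ is exactly [GM, Theorem 1.3]. Suppose that $\sigma$ vanishes on $\pi_2(Q)$. We reduce to the standard form on a torus bundle over $Q$. This use of symplectic reduction is in the spirit of Macarini [Ma].

**Step 1: the torus bundle.** The classes in $H^2(Q;\mathbb R)$ that vanish on $\pi_2(Q)$ form a subspace spanned by integral classes. A fibrewise translation changes $\sigma$ by an arbitrary exact form and preserves boundedness. So we may assume that $\sigma=\sigma_a$ for some $a\in\mathbb R^r$, where
$$\sigma_\mu=\sum_{l=1}^r\mu_l\,\eta_l\qquad(\mu\in\mathbb R^r)$$
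and the $\eta_l$ are closed 2-forms with integral periods that vanish on $\pi_2(Q)$.

Let $\rho:P\to Q$ be a principal $T^r=\mathbb R^r/\mathbb Z^r$-bundle with a connection $(\theta_l)$ satisfying $d\theta_l=\rho^*\eta_l$. The boundary map $\pi_2(Q)\to\pi_1(T^r)$ is given by the periods of the $\eta_l$, so it vanishes. Thus $\pi_1(T^r)\to\pi_1(P)$ is injective, and $\pi_m(P)\cong\pi_m(Q)$ for $m\ge2$. In particular, $P$ is not aspherical.

Write covectors on $P$ as $\rho^*p+\sum\mu_l\theta_l$. This defines a principal $T^r$-bundle
$$(\Psi,\mu):T^*P\to T^*Q\times\mathbb R^r,$$
and
$$d\lambda_P=\Psi^*d\lambda+\sum_l\mu_l\,\Psi^*\tau^*\eta_l+\sum_l d\mu_l\wedge\theta_l.\tag{7}$$
Given a bounded open set $U\subset T^*Q$, the set
$$\widehat U=\{\Psi\in U,\ |\mu-a|<1\}\subset T^*P$$
is bounded. It has finite capacity by the case already proved. We show that $c^\circ_{HZ}(U)\le2c^\circ_{HZ}(\widehat U)$.

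**Step 2: stability of slowness.** Let $H\in C_c^\infty(U)$ be slow for $\omega_{\sigma_a}$, with maximum $m>0$. By Sard's theorem, its critical values form a compact null set. Choose a smooth function $\psi:\mathbb R\to[0,1]$ whose support is a compact set of regular values in $(0,m)$, with $\int\psi\ge m/2$. Put
$$h(z)=\int_0^{H(z)}\psi(t)\,dt.$$
We claim that there is $\delta\in(0,1)$ such that $h$ is slow for $\omega_{\sigma_\mu}$ whenever $|\mu-a|<\delta$.

Write $X^\mu$ for Hamiltonian vector fields with respect to $\omega_{\sigma_\mu}$. Then $X_h^\mu=\psi(H)X_H^\mu$. If the claim fails, there are $\mu^{(\nu)}\to a$ and nonconstant contractible orbits of $X_H^{\mu^{(\nu)}}$ with periods $T_\nu\le1$, all lying in the compact set $Z=H^{-1}(\operatorname{supp}\psi)$.

The field $X_H^a$ has no zero on $Z$, so a flow-box argument bounds the $T_\nu$ away from zero. A subsequence of the orbits then converges to a nonconstant orbit of $X_H^a$ of period at most $1$. This orbit is contractible, being a uniform limit of contractible loops. That contradicts the slowness of $H$ and proves the claim.

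**Step 3: lifting.** Choose a smooth function $\chi:\mathbb R^r\to[0,1]$, supported in $\{|\mu-a|<\delta\}$ and equal to $1$ near $a$. Define
$$\widehat H=\chi(\mu)\cdot(h\circ\Psi)\in C_c^\infty(\widehat U).$$
It is nonnegative, and it attains its maximum $\max h\ge m/2$ on an open set.

The function $\widehat H$ is $T^r$-invariant, so its flow preserves $\mu$. Restricting (7) to a level of $\mu$ shows that
$$\Psi_*X_{\widehat H}=\chi(\mu)X_h^\mu.$$
Consider a contractible orbit of $\widehat H$ of period at most $1$. By Step 2, its projection to $T^*Q$ is constant. The orbit thus lies in one torus fibre, where the flow is linear. If it were nonconstant, it would represent a nonzero element of $\pi_1(T^r)$, and hence of $\pi_1(P)$. So it is constant, and $\widehat H$ is slow.

It follows that $m\le2c^\circ_{HZ}(\widehat U)$. Since $\widehat U$ does not depend on $H$, this proves Theorem A. ∎

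### Proof of Corollary B

We use the almost existence theorem of Hofer–Zehnder and Struwe in its $\pi_1$-sensitive form ([HZ, §4.2], [MS]). It states that if a compact regular level has a neighbourhood of finite $c^\circ_{HZ}$, then almost every nearby level carries a nonconstant periodic orbit that is contractible in the ambient manifold. Together with Theorem A, this gives the first assertion.

Near a closed hypersurface of contact type, the Liouville flow produces a foliation by hypersurfaces with conjugate characteristic foliations. Apply the almost existence theorem to the flow parameter, and transport one of the resulting orbits back to the original hypersurface. This gives the second assertion. ∎
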